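# Chaos and Universal Dynamics for the Euler Equations in Dimension Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an ideal incompressible fluid, without forcing, on a closed Riemannian manifold. The solutions we study consist of layers carried by the mean flux of the fluid. The geometry makes this flux behave like the momentum of a pendulum.

We show that every flat torus of dimension $d\ge4$ has arbitrarily small real-analytic deformations on which the Euler equations have a horseshoe of real-analytic solutions.

We then exhibit a single closed four-manifold, with a single real-analytic metric, whose Euler flow is universal. Every symplectic map of a ball, of any dimension, is approximated by a first return map on a compact invariant manifold of smooth solutions. In particular, this one flow contains the suspension of every hyperbolic set. In earlier universality theorems for the Euler equations, the manifold depends on the dynamics to be realized, and its dimension is unbounded.

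## 1. Introduction

The purpose of this paper is to show that the Euler equations of a fixed, low-dimensional manifold can contain dynamics of arbitrary complexity. We view the equations as a flow on the space of smooth velocity fields. Thus it is the velocity field that evolves chaotically, and not merely the fluid particles.

Tao [Tao] and Torres de Lizaur [TdL] embedded very general finite-dimensional systems into the Euler equations. They use manifolds $SO(N)\times\mathbb T^N$, where $N$ grows with the system and with the accuracy required. The chaotic example of [TdL] has dimension 21. Two questions remain after these works.

1. Is there *one* Riemannian manifold whose Euler flow contains all hyperbolic dynamics, and approximates all symplectic dynamics?
2. How small can the dimension of a manifold with chaotic Euler flow be?

We answer the first question affirmatively, in dimension four. For the second, we obtain chaos in every dimension $d\ge4$, arbitrarily close to any flat metric on the torus. We do not reach dimensions two and three, nor the flat metric itself.

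### 1.1. Models considered in this paper

On a closed Riemannian manifold we write the Euler equations as
$$\partial_tu^\flat+\iota_u\,du^\flat=-d\Pi,\qquad \operatorname{div}u=0.\tag{1.1}$$
Here $u^\flat$ is the one-form dual to $u$, and $\Pi$ is the Bernoulli function. Smooth solutions are determined by their initial data [EM]. We call a finite-dimensional manifold of smooth velocity fields *invariant* if it carries a complete flow whose orbits solve (1.1).

Throughout, $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $\langle f\rangle$ is the mean of a function on $\mathbb T$.

**1.1.1. Deformed flat tori.** Let $g_0$ be the Euclidean metric on $\mathbb R^d/\Lambda$, where $d\ge4$ and $\Lambda$ is a lattice. Choose linearly independent vectors $k_1,k_2$ with $k_j\cdot\Lambda\subset2\pi\mathbb Z$. Multiplying the metric by a constant does not affect (1.1), so we assume $|k_1|=1$.

Put $x_j=k_j\cdot x\in\mathbb T$ for $j=1,2$. Let $y_1,\dots,y_{d-2}$ be orthonormal linear coordinates on the orthogonal complement of $k_1,k_2$. Only $dy_j$ and $\partial_{y_j}$ will be used, and these are defined on the torus. Then
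$$g_0=\sum G_{ij}\,dx_idx_j+\sum dy_j^2,\qquad G^{-1}=(k_i\cdot k_j).$$
For small $\beta>0$ we set $w(x)=1+\beta\cos x$ and
$$g_\beta=\sum_{i,j=1}^2(G+D^2\Phi)_{ij}\,dx_idx_j+\frac{dy_1^2}{w(x_1)}+\frac{dy_2^2}{w(x_2)}+\sum_{j\ge3}dy_j^2 .\tag{1.2}$$
The periodic function $\Phi(x_1,x_2)$ is chosen so that $g_\beta$ and $g_0$ have the same volume form:
$$\det(G+D^2\Phi)=w(x_1)\,w(x_2)\det G.\tag{1.3}$$

**1.1.2. The Heisenberg manifold times a circle.** Let $\mathrm{Nil}^3$ be the quotient of $\mathbb R^3$ by the maps
$$(x_1,x_2,x_3)\mapsto(x_1+j,\ x_2+k,\ x_3+jx_2+l),\qquad j,k,l\in\mathbb Z.$$
It carries the coframe $dx_1$, $dx_2$, $\alpha=dx_3-x_1dx_2$. We denote the dual frame by $e_1,e_2,e_3$.

Let $M=\mathrm{Nil}^3\times\mathbb T$, with coordinate $s$ on $\mathbb T$. Identify $\mathbb R^2$ with $\mathbb C$. For $b\ge0$ and $a=\sqrt{1+b^2}$, the real-linear map
$$\Gamma_s\,m=a\,m+b\,e^{is}\,\overline m$$
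is symmetric and positive, and has determinant one. Given a smooth function $W>0$ on $\mathbb T$ with $\langle W\rangle=1$, we consider the metric
$$g=W(s)\,ds^2+\sum_{i,j=1}^2(\Gamma_s^{-1})_{ij}\,dx_idx_j+\frac{\alpha^2}{W(s)} .\tag{1.4}$$
Its volume form is $ds\wedge dx_1\wedge dx_2\wedge\alpha$.

### 1.2. Overview of the mechanism

A mean flux through a family of hypersurfaces displaces all of them by a common amount $X$. When the metric varies across the family, the kinetic energy of the tangential motion depends on $X$, and acts as a potential energy.

On the tori (1.2) this produces two coupled penduli. On $M$ it produces one pendulum, whose potential can be prescribed through the initial velocity, coupled to any number of linear oscillators. Each oscillator occupies its own layer. For this reason the number of degrees of freedom is not limited by the dimension of $M$.

### 1.3. Relation with Melnikov theory

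We analyze the system on the tori from the point of view of Gidea and de la Llave [GL]. The energy of the pendulum is a slow variable. Its change along a separatrix is given, to first order, by an integral that is valid on the whole normally hyperbolic manifold, whatever the motion there. Moreover, jumps that are separated in time can be treated independently.

On the tori we apply this method directly, to compute a splitting. On $M$ our construction bears a resemblance to it. The pendulum visits a long chain of saddles, and the Melnikov integral of each jump determines the time spent near the next saddle. We make the jumps so fast that the integrals are explicit, and no persistence theorem is then needed.

### 1.4. Organization of the paper

Section 2 contains the hypotheses, the results and a comparison with the literature. Section 3 contains the proofs. Appendix A states the known theorems that we use.

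## 2. Set-up and main results

### 2.1. Assumptions

The first assumption concerns the tori, and the other two concern $M$.

**H1.** *The number $\lambda=k_1\cdot k_2$ is not zero.*

This can be arranged on every flat torus, by replacing $k_2$ with $k_1+k_2$ if necessary.

**H2.** *The constant $b$ is positive.*

**H3.** *No Fourier coefficient of $W$ vanishes.*

For example, take $0<b<1$ and $W(s)=1+2\sum_{k\ge1}b^k\cos ks$. Then $g$ is real-analytic, and it tends to the standard product metric as $b\to0$.

### 2.2. Main results

**Proposition 2.1.** *For small $\beta>0$, equation (1.3) has a real-analytic solution $\Phi$, which tends to zero in $C^\infty$ as $\beta\to0$. Given $\kappa_1,\kappa_2>0$, let $\theta_j(x)=\sqrt{2\kappa_j/\beta}\,(1+\cos x)$. The fields*
$$u=\sum_{j=1}^2\Big(c_j\,\partial_{x_j}+w(x_j)\,\theta_j(x_j-X_j)\,\partial_{y_j}\Big),\qquad (X,c)\in\mathbb T^2\times\mathbb R^2,\tag{2.1}$$
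*form an invariant manifold for the metric $g_\beta$. In the variables $X$ and $(p_1,p_2)=Gc$, the Euler flow on it is the flow of the Hamiltonian*
$$H=\tfrac12|p_1k_1+p_2k_2|^2+\kappa_1\cos X_1+\kappa_2\cos X_2 .\tag{2.2}$$

**Theorem 2.2.** *Assume **H1**. Let $\kappa_1=1$, and let $\kappa_2=\varepsilon>0$ be small enough. Then some energy level of (2.2) contains a hyperbolic periodic orbit with a transverse homoclinic orbit.*

*Consequently, for every small $\beta>0$, the Euler flow of $g_\beta$ has a compact invariant set of real-analytic velocity fields on which it is the suspension of a horseshoe. Its topological entropy on this set is positive.*

We turn to $M$. Fix $n\ge1$ and numbers $\omega_1,\dots,\omega_n>0$. A *profile* is a smooth function $\omega$ on $\mathbb T$, of minimal period $2\pi$, which equals $\omega_j$ on an arc $J_j\subset(0,2\pi)$ for each $j$. The arcs are required to be disjoint.

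Choose real functions $\chi_j\in C_c^\infty(J_j)$ with $\langle\chi_j^2\rangle=1$. Extend $\varphi_j(\rho)=\chi_j(\rho)e^{i\rho/2}$ periodically from $(0,2\pi)$. For $(X,c,z)\in\mathbb T\times\mathbb R\times\mathbb C^n$ define $u$ by
$$u^\flat=c\,W(s)\,ds+m_1dx_1+m_2dx_2+\omega(s-X)\,\alpha,\qquad m_1+im_2=\sum_{j=1}^n\varphi_j(s-X)\,z_j.\tag{2.3}$$
We also set
$$V(X)=\tfrac12\big\langle W(\cdot+X)\,\omega^2\big\rangle+\text{const},\qquad Q(X,z)=\tfrac12\sum_{j=1}^n\Big(a|z_j|^2+b\operatorname{Re}\big(e^{iX}\bar z_j^{\,2}\big)\Big).$$

**Proposition 2.3.** *(a) The fields (2.3) form an invariant manifold for the metric (1.4). The Euler flow on it is*
$$\dot X=c,\qquad \dot c=-V'(X)-\partial_XQ,\qquad \dot z_j=i\omega_j\big(az_j+be^{iX}\bar z_j\big),\tag{2.4}$$
*and it preserves $H=\frac12c^2+V+Q$.*

*(b) Under **H3**, every continuous function on $\mathbb T$ is a uniform limit of potentials $V$ of profiles with the given values $\omega_j$.*

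The following is our main result. The metric in it is fixed before the dimension $n$, the map $F$ and the accuracy are chosen.

**Theorem 2.4.** *Let $g$ be a metric (1.4) on $M$ satisfying **H2** and **H3**. Let $n,r\ge1$ and $\delta>0$. Let $F$ be a smooth symplectic embedding, into $\mathbb R^{2n}$, of a neighborhood of a closed ball $B\subset\mathbb R^{2n}$.*

*Then the Euler flow of $(M,g)$ has an invariant manifold $\mathcal N\cong\mathbb T\times S^{2n}$ of smooth velocity fields, with a transverse section $\Sigma\subset\mathcal N$, having the following property. In a suitable chart, $\Sigma$ is an open subset of $\mathbb R^{2n}$ containing $B$. In this chart the first return map $\mathcal T$ is defined on $B$, is symplectic, and satisfies*
$$\|\mathcal T-F\|_{C^r(B)}<\delta .$$

**Corollary 2.5.** *Let $g$ be as in Theorem 2.4. Let $\mathcal K$ be a compact hyperbolic set of a smooth diffeomorphism $f$ of a closed manifold of any dimension. Then the Euler flow of $(M,g)$ has a compact invariant set of smooth velocity fields on which it is topologically equivalent to the suspension of $f|_{\mathcal K}$.*

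Thus one Euler flow contains all horseshoes, all hyperbolic solenoids and all Anosov diffeomorphisms.

**Remark 2.6.** Taking the product with a closed Riemannian manifold extends Theorem 2.4 and Corollary 2.5 to every dimension $d\ge4$. We make no claim about the stability of our invariant manifolds in the full phase space.

### 2.3. Comparison with related works

The closest work is [TdL], which builds on [Tao]. It shows that every vector field on a closed manifold can be perturbed so as to embed in the Euler flow of some Riemannian manifold. Theorem 2.4 fixes both the manifold and the metric, and brings the dimension down to four. On the other hand, it concerns symplectic return maps, so it does not contain the theorem of [TdL] for general vector fields.

Invariant fields on a compact quotient of a Lie group give another finite-dimensional reduction of (1.1). These reductions can be non-integrable, for instance on $SO(4)$ [Koz]. They cannot give chaos in dimension four, because the coadjoint orbits of a four-dimensional unimodular group have dimension at most two.

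On flat tori, quasi-periodic solutions were constructed in [CF, EPT]. For forced viscous fluids, chaotic dynamics is obtained in [Vak] for a Boussinesq model, and in [NS] for the planar Navier–Stokes equations with Kolmogorov forcing. To our knowledge, no chaotic invariant set of smooth solutions was known for (1.1) in dimension four.

Several of our ingredients come from other works.

- The use of advected momenta along the fibers of a warped product as a source of forces is taken from [Tao].
- The interaction between vorticity and the harmonic part of the velocity is studied in [YN].
- Horseshoes for coupled penduli go back to [HM]. Our computation of the splitting follows [GL].
- The logarithmic twist near a saddle-center appears in [Ler, Rag].
- The notion of universality, and the approximation theorem (A3) below, are due to Turaev [Tur]. Generating maps by shears goes back to [AL].

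The new steps are the reductions (2.1) and (2.3), and the proof that (2.4) is universal when only the potential may be varied.

## 3. Proofs of the results

### 3.1. Proof of Proposition 2.1

The map $\Phi\mapsto\det(G+D^2\Phi)/\det G-1$ sends $C^{r+2,1/2}(\mathbb T^2)$ into the functions of mean zero in $C^{r,1/2}(\mathbb T^2)$. Its derivative at zero is the Laplacian of $G$, which is an isomorphism between the subspaces of mean zero. The function $w(x_1)w(x_2)-1$ has mean zero.

The implicit function theorem therefore solves (1.3) for small $\beta$. By local uniqueness, the solution tends to zero in every $C^r$. It is real-analytic, since it solves an analytic elliptic equation.

By (1.3) the volume form is constant, so the fields (2.1) are divergence-free. Writing $\theta_j$ for $\theta_j(x_j-X_j)$, we have
$$u^\flat=\sum_jp_j\,dx_j+d(c\cdot\nabla\Phi)+\sum_j\theta_j\,dy_j,\qquad du^\flat=\sum_j\theta_j'\,dx_j\wedge dy_j .$$
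Hence, up to an exact form,
$$\partial_tu^\flat+\iota_udu^\flat=\sum_j(c_j-\dot X_j)\,\theta_j'\,dy_j+\sum_j\big(\dot p_j-w(x_j)\theta_j\theta_j'\big)\,dx_j .$$
The right side is exact provided that $\dot X_j=c_j$ and $\dot p_j=\langle w\,\theta_j\theta_j'\rangle$. The last mean equals $-\partial_{X_j}\frac12\langle w\,\theta_j(\cdot-X_j)^2\rangle$, and
$$\tfrac12\big\langle w\,\theta_j(\cdot-X_j)^2\big\rangle=\frac{3\kappa_j}{2\beta}+\kappa_j\cos X_j .$$
These are the Hamilton equations of (2.2). Their flow is complete, because the energy levels are compact. Finally, $(X,c)\mapsto u$ is an embedding into a finite-dimensional space of analytic fields. ∎

### 3.2. Proof of Theorem 2.2

**3.2.1. The slow variable.** Put $q=X_1$, $\vartheta=X_2$, $I=p_2$, $p=p_1+\lambda p_2$, and $\mu=|k_2|^2-\lambda^2>0$. The equations become
$$\dot q=p,\qquad \dot p=\sin q+\varepsilon\lambda\sin\vartheta,\qquad \dot\vartheta=\mu I+\lambda p,\qquad \dot I=\varepsilon\sin\vartheta .$$
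The energy of the pendulum, $P=\frac12p^2+\cos q-1$, satisfies
$$H=1+P+\tfrac12\mu I^2+\varepsilon\cos\vartheta,\qquad \dot P=\varepsilon f,\qquad f=\lambda p\sin\vartheta .$$

For $\varepsilon=0$, the cylinder $\{p=q=0\}$ is normally hyperbolic. Fix $I_0\neq0$, put $\nu=\mu I_0$, and work on the level $H=1+\frac12\mu I_0^2$. The circle $I=I_0$ of the cylinder is a hyperbolic periodic orbit $\gamma_0$ in this level. It has the separatrix
$$q^0(\sigma)=4\arctan e^\sigma,\qquad p^0(\sigma)=2/\cosh\sigma .$$

By (A1), $\gamma_0$ continues to a hyperbolic periodic orbit $\gamma_\varepsilon$ at distance $O(\varepsilon)$. Since $P$ and $dP$ vanish on the cylinder, $P=O(\varepsilon^2)$ on $\gamma_\varepsilon$.

**3.2.2. The Melnikov integral.** Near the separatrix, $(\vartheta,P)$ are coordinates on the section $q=\pi$ of the energy level. By (A1), the stable and unstable manifolds of $\gamma_\varepsilon$ cut the section in graphs $P=P^s_\varepsilon(\vartheta)$ and $P=P^u_\varepsilon(\vartheta)$. These functions are smooth in $(\varepsilon,\vartheta)$ and vanish for $\varepsilon=0$. It remains to identify their derivatives in $\varepsilon$.

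Let $x(\sigma)$ be the orbit starting at a point of the stable graph. Let $x^+(\sigma)$ be the orbit in $\gamma_\varepsilon$ to which it is asymptotic. Then
$$P(x(0))-P(x^+(0))=-\varepsilon\int_0^\infty\big[f(x(\sigma))-f(x^+(\sigma))\big]\,d\sigma .$$
The integrand is bounded by $Ce^{-\sigma/2}$, uniformly in $\varepsilon$. We divide by $\varepsilon$ and let $\varepsilon\to0$, noting that $f=0$ on $\gamma_0$. This gives
$$\partial_\varepsilon P^s_\varepsilon\big|_{\varepsilon=0}=-\int_0^\infty f\,d\sigma,$$
where the integral is taken along the unperturbed separatrix. In the same way, $\partial_\varepsilon P^u_\varepsilon|_{\varepsilon=0}=\int_{-\infty}^0f\,d\sigma$.

On the separatrix, $\vartheta(\sigma)=\vartheta+\nu\sigma+\lambda(q^0(\sigma)-\pi)$. Therefore, in the $C^1$ sense,
$$P^u_\varepsilon-P^s_\varepsilon=\varepsilon\lambda\operatorname{Im}\big(e^{i\vartheta}A(\nu)\big)+O(\varepsilon^2),\qquad A(\nu)=\int_{-\infty}^\infty p^0(\sigma)\,e^{i\lambda(q^0(\sigma)-\pi)}\,e^{i\nu\sigma}\,d\sigma .$$

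The function $A$ is the Fourier transform of a non-zero function. Being continuous, it is non-zero at some $\nu\ne0$, and we choose $I_0$ accordingly. By **H1**, the leading term then has simple zeros. These give transverse homoclinic points for small $\varepsilon>0$. The last assertion of the theorem follows from (A2) and Proposition 2.1. ∎

### 3.3. Proof of Proposition 2.3

(a) Write $m=m_1+im_2$ and $v=v_1+iv_2=\Gamma_sm$. We use a dot for the Euclidean product and a prime for $\partial_s$. The field defined by (2.3) is
$$u=c\,\partial_s+v_1e_1+v_2e_2+W\omega\,e_3 .$$
The four frame fields preserve the volume. The coefficient $c$ is constant in space, and the others depend only on $s$. So $u$ is divergence-free.

Since $d\alpha=-dx_1\wedge dx_2$, we find
$$\iota_udu^\flat=c\,(m_1'dx_1+m_2'dx_2+\omega'\alpha)-(m'\cdot v+W\omega\omega')\,ds+\omega\,(v_2dx_1-v_1dx_2).$$
Hence (1.1) holds if
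$$(\partial_t+c\,\partial_s)\,\omega=0,\qquad(\partial_t+c\,\partial_s)\,m=i\omega v,\qquad \dot c=\langle m'\cdot v+W\omega\omega'\rangle .\tag{3.1}$$
Indeed, the last equation says that the coefficient of $ds$ has mean zero, so that the remaining one-form is exact.

The first equation in (3.1) holds when $\dot X=c$. For the second, note that $e^{i\rho}\overline{\varphi_j(\rho)}=\varphi_j(\rho)$. It follows that
$$v=\sum_j\varphi_j(s-X)\big(az_j+be^{iX}\bar z_j\big).$$
As $\omega=\omega_j$ on the support of $\varphi_j$, the second equation reduces to the equations for $z_j$ in (2.4). Integration by parts turns the third into
$$\dot c=-\tfrac12\langle m\cdot\Gamma_s'm\rangle-\tfrac12\langle W'\omega^2\rangle=-\partial_XQ-V'(X).$$

The vector $\dot z_j$ is orthogonal to $\nabla_{z_j}Q=az_j+be^{iX}\bar z_j$, so $H$ is conserved. Since $a>b$, the levels of $H$ are compact, and the flow is complete.

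The coefficient of $\alpha$ in (2.3) determines $X$, because $\omega$ has minimal period $2\pi$. The other coefficients then determine $c$ and $z$ linearly. Since $\omega'\not\equiv0$, the map $(X,c,z)\mapsto u$ is also an immersion.

(b) It suffices to approximate a real trigonometric polynomial $V_*$. By **H3**, there is a real trigonometric polynomial $\varrho$ such that $\frac12\langle W(\cdot+X)\varrho\rangle=V_*(X)$. Adding a constant to $\varrho$ changes this mean by a constant, so we may assume $\varrho>0$.

Modify $\sqrt\varrho$ on a short arc, keeping a fixed bound. Do this so that the new function $\omega$ takes the values $\omega_j$ on $n$ disjoint subarcs, and is negative somewhere on the arc. The last condition forces its minimal period to be $2\pi$. As the arc shrinks, $\omega^2\to\varrho$ in $L^1$. Hence, with a suitable additive constant, $V\to V_*$ uniformly. ∎

### 3.4. Proof of Theorem 2.4

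**3.4.1. The return map.** Fix rationally independent numbers $\omega_1,\dots,\omega_n>0$. Give $\mathbb C^n$ the constant symplectic form $\Upsilon$ for which the Hamiltonian vector field of a function $f$ is
$$Y_f=(i\omega_j\nabla_{z_j}f)_{j}.$$
The group $\mathcal G=SL(2,\mathbb R)^n$ acts factor by factor and preserves $\Upsilon$. Let $K\subset\mathcal G$ be the torus of rotations. A single $2\times2$ matrix will act in the same way on all factors.

Suppose that $V<0$, and put $U=-2V$. The only critical points of $H$ have $c=0$ and $z=0$. So $\mathcal N=\{H=0\}$ is a regular level, diffeomorphic to $\mathbb T\times S^{2n}$. We take $\Sigma=\{X=0,\ c>0\}\subset\mathcal N$, with coordinate $z$. While $c>0$, the orbits in $\mathcal N$ satisfy
$$\frac{dz}{dX}=\frac{Y_{Q(X,\cdot)}(z)}{\sqrt{U(X)-2Q(X,z)}} .\tag{3.2}$$
The right side is the Hamiltonian field of $-\sqrt{U-2Q}$. Let $\mathcal T_U$ be the solution map of (3.2) from $X=0$ to $X=2\pi$. It is symplectic, and where it is defined it is the first return map to $\Sigma$.

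We also use (3.2) for piecewise continuous functions $U$ with positive lower bound. In that case we require the radicand to remain positive along the solutions, including its one-sided limits at the jumps.

Suppose that such a map $\mathcal T_U$ is defined on a compact set. Interpolate $U$ linearly across short intervals around its jumps, and then apply Proposition 2.3(b). The radicand remains bounded away from zero. The right side of (3.2) and its $z$-derivatives change little in $L^1(dX)$. By Gronwall's inequality, $\mathcal T_U$ is therefore a $C^r$ limit, on that compact set, of true return maps of the Euler flow. *So it is enough to construct a piecewise continuous $U$.*

**3.4.2. Chains of saddle passages.** Let
$$h(\zeta)=\tfrac12|\zeta|^2,\qquad D=\operatorname{diag}\big(\sqrt{a+b},\sqrt{a-b}\big),\qquad C_X=D\,e^{-iX/2}\in SL(2,\mathbb R).$$
Then $Q(X,\cdot)=h\circ C_X$. For a function $\tau$ of one variable, define the twist
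$$\Psi_\tau(\zeta)=\big(e^{i\omega_j\tau(h(\zeta))}\zeta_j\big)_j .$$
Following the flow of $Q(X,\cdot)$, with $X$ frozen, for the time $\tau(Q)$ gives the map $C_X^{-1}\Psi_\tau C_X$.

We call a map *elementary* if it has the form $R\,\Psi_\tau$, where
$$R\in K,\qquad \tau(h)=-t\log(e-h),\qquad t\ge0,\quad e>0 .$$
Its domain is $\{h<e\}$ if $t>0$, and all of $\mathbb C^n$ if $t=0$. Rotations commute with twists. Hence composing an elementary map with elements of $K$, on either side, gives an elementary map.

A *chain* is a composition
$$\Theta=(C_{X_m}^{-1}E_mC_{X_m})\circ\dots\circ(C_{X_0}^{-1}E_0C_{X_0}),\qquad 0\le X_0<\dots<X_m\le2\pi,$$
in which the maps $E_i$ are elementary.

**Lemma 3.1.** *Let a chain $\Theta$ be defined on a compact set. Then one can choose $\varepsilon>0$ and $U$ so that $\zeta\mapsto\varepsilon^{-1}\mathcal T_U(\varepsilon\zeta)$ is as close to $\Theta$ as we wish, in $C^r$ on that set.*

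*Proof.* For $t>0$ and large $\Xi$,
$$\int_{-\Xi}^{\Xi}\frac{d\xi}{\sqrt{2(e-h)+\xi^2/t^2}}=2t\operatorname{arsinh}\frac{\Xi}{t\sqrt{2(e-h)}}=\text{const}(\Xi,t)-t\log(e-h)+O(\Xi^{-2}).$$
The error is small in $C^r$ on compact subsets of $\{h<e\}$. By Kronecker's theorem, the rotations $(e^{i\omega_jT})_j$ with $T>0$ are dense in $K$. We may therefore replace each $E_i$ by $\Psi_{\tau_i}$, where
$$\tau_i(h)=T_i+\int_{-\Xi}^{\Xi}\frac{d\xi}{\sqrt{2(e_i-h)+\xi^2/t_i^2}},\qquad T_i>0 .$$
When $t_i=0$ we omit the integral, and also the first interval below. From now on $\Xi$ and the $T_i$ are fixed.

Choose points $X_i^\varepsilon\to X_i$ such that the following intervals lie in $(0,2\pi)$ and do not overlap. Define

- $U=2\varepsilon^2e_i+(X-X_i^\varepsilon)^2/t_i^2$ on the interval $|X-X_i^\varepsilon|\le\varepsilon\Xi$;
- $U=\varepsilon$ on the adjacent interval to the right, of length $T_i\sqrt\varepsilon$;
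- $U=1/\varepsilon$ on the rest of the circle.

Put $z=\varepsilon\zeta$. On the first interval, with $X=X_i^\varepsilon+\varepsilon\xi$, equation (3.2) reads
$$\frac{d\zeta}{d\xi}=\frac{Y_{Q(X,\cdot)}(\zeta)}{\sqrt{2(e_i-Q(X,\zeta))+\xi^2/t_i^2}} .$$
As $\varepsilon\to0$, this converges to the same equation with $X$ frozen at $X_i$. The limit equation conserves $Q(X_i,\cdot)$. It follows the flow of this function for the time given by the integral in $\tau_i$.

On the second interval we use $X/\sqrt\varepsilon$ as independent variable. The equation becomes $\zeta'=Y_Q/\sqrt{1-2\varepsilon Q}$, and the limit is the same flow for the time $T_i$. On the rest of the circle, $d\zeta/dX=O(\sqrt\varepsilon)$.

Each of these limits holds with all derivatives in $\zeta$, and there are finitely many intervals. Composing them proves the lemma. ∎

**Remark 3.2.** The first interval is a passage over a saddle of the pendulum. The energy $\frac12c^2+V$ has derivative $-c\,\partial_XQ$. Along the jump from $X_i$ to $X_{i+1}$ it therefore changes by the Melnikov integral
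$$-\int c\,\partial_XQ\,dt=\varepsilon^2\big(Q(X_i,\zeta)-Q(X_{i+1},\zeta)\big)+o(\varepsilon^2).$$
Assumption **H2** makes this splitting non-trivial. The next lemma exploits that fact.

**3.4.3. Freedom in the linear part.** The points $X_i$ of a chain must increase, and must stay in $[0,2\pi]$. We now replace this restriction by a smallness condition.

**Lemma 3.3.** *For every $k\ge1$ there is a neighborhood $\mathcal U_k$ of the identity in $\mathcal G$ with the following property. If $L_1,\dots,L_k\in\mathcal U_k$ and $E_1,\dots,E_k$ are elementary, then*
$$(L_k^{-1}E_kL_k)\circ\dots\circ(L_1^{-1}E_1L_1)=D\,\Theta\,D^{-1}\tag{3.3}$$
*for some chain $\Theta$.*

*Proof.* Take $m=2k+2$ and $X_i=2\pi i/m$. Then $C_0=D$, $C_{2\pi}=-D$, and
$$C_{X_{i+1}}C_{X_i}^{-1}=De^{-i\pi/m}D^{-1}=:N .$$
The maps $D\Theta D^{-1}$ with these points $X_i$ are thus the products
$$-E'_m\,N\,E'_{m-1}\,N\cdots N\,E'_0\tag{3.4}$$
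with arbitrary elementary maps $E_i'$. The sign can be absorbed in $E'_m$.

By **H2**, the matrix $D^2$ is not scalar, so it does not commute with the rotation $e^{-i\pi/m}$. Hence $N$ is not a rotation, and $\|N\|>1$.

Two matrices in $SL(2,\mathbb R)$ with the same norm differ by rotations on the left and on the right. As $R$ runs over the rotations, $\|NRN\|$ takes the values $1$ and $\|N\|^2$, as one sees by writing $N$ in singular value form. It therefore takes all intermediate values. The rotations in the $n$ factors are independent. It follows that $KNKNK$ contains every element of $\mathcal G$ whose factors have norm at most $\|N\|^2$.

Let $\mathcal U_k$ consist of the elements whose factors have norm less than $\|N\|$. Inversion preserves the norm in $SL(2,\mathbb R)$. So the $k+1$ linear maps
$$L_1,\quad L_2L_1^{-1},\quad\dots,\quad L_kL_{k-1}^{-1},\quad L_k^{-1}$$
all belong to $KNKNK$. Substituting these expressions in the left side of (3.3) gives a product of the form (3.4). ∎

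**3.4.4. From twists to shears.** Let $\zeta_0=(1,\dots,1)\in\mathbb C^n$. Choose linear Darboux coordinates $(q,p)$ for $\Upsilon$ in which $q_1(\mathsf w)=\zeta_0\cdot\mathsf w$. We use them to identify $(\mathbb C^n,\Upsilon)$ with the standard $\mathbb R^{2n}$.

For a linear form $\ell$ and a function $\psi$ of one variable, define the shear
$$S_{\ell,\psi}(\mathsf w)=\mathsf w+\psi(\ell(\mathsf w))\,Y_\ell .$$
It preserves $\ell$, so $S_{\ell,\psi_1}\circ S_{\ell,\psi_2}=S_{\ell,\psi_1+\psi_2}$. We call it *admissible* if
$$\frac{\partial\ell}{\partial q_1}>0,\qquad \psi(\sigma)=t_0-t\log(e-\sigma),\qquad t\ge0,\quad t_0,e\in\mathbb R .$$
Its domain is then $\{\ell<e\}$. A *word* is a finite composition of admissible shears.

**Lemma 3.4.** *Let a word $\mathcal W$ be defined on a compact set. Then one can choose a chain $\Theta$ and an affine conformally symplectic map $\iota$ so that $\iota^{-1}\Theta\,\iota$ is as close to $\mathcal W$ as we wish, in $C^r$ on that set.*

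*Proof.* Let $k$ be the length of the word. For $L\in\mathcal G$ put
$$\ell_L(\mathsf w)=(L^{\mathsf T}L\zeta_0)\cdot\mathsf w ,$$
which is the differential of $h\circ L$ at $\zeta_0$. Traceless symmetric $2\times2$ matrices can send a given non-zero vector to any vector. Hence $L\mapsto\ell_L$ is a submersion at the identity. In particular, the forms $\ell_L$ with $L\in\mathcal U_k$ fill a neighborhood of $q_1$.

We first bring the forms of the word into this neighborhood. If $Z$ is linear and symplectic and $\kappa>0$, then
$$Z^{-1}S_{\ell,\psi}Z=S_{\ell\circ Z,\psi},\qquad S_{\kappa\ell,\psi}=S_{\ell,\,\kappa\psi(\kappa\,\cdot)} .$$
The class of admissible functions $\psi$ is preserved by the second operation. Let $Z$ multiply $q_1$ by a large number, divide $p_1$ by the same number, and fix the other coordinates. For each of the $k$ forms $\ell$ in the word, a positive multiple of $\ell\circ Z$ is then as close to $q_1$ as we wish.

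Conjugation does not change the length of the word. So we may assume that its shears are $S_{\ell_{L_i},\psi_i}$ with $L_i\in\mathcal U_k$.

Consider one of them, $S_{\ell_L,\psi}$. For small $\eta>0$ put
$$\tau(h)=\eta\,\psi\Big(\frac{h-h(L\zeta_0)}{\eta}\Big)=\text{const}-\eta t\log\big(h(L\zeta_0)+\eta e-h\big).$$
The twist $\Psi_\tau$ is elementary, since the constant contributes an element of $K$.

Let $A_L$ be the matrix of the linear field $Y_{h\circ L}$, so that $A_L\zeta_0=Y_{\ell_L}$. Then
$$L^{-1}\Psi_\tau L(\zeta_0+\eta\mathsf w)=\exp\Big(\eta\,\psi\big(\ell_L(\mathsf w)+\eta\,h(L\mathsf w)\big)\,A_L\Big)(\zeta_0+\eta\mathsf w).$$
In the coordinate $\mathsf w$ this map equals $S_{\ell_L,\psi}+O(\eta)$, in $C^r$ on compact subsets of $\{\ell_L<e\}$.

We compose these $k$ approximations, with a common $\eta$, and apply Lemma 3.3. The chart is $\iota(\mathsf w)=D^{-1}(\zeta_0+\eta Z^{-1}\mathsf w)$. ∎

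**3.4.5. Density of words.** The admissible shears all have a twist of the same sign, so they do not form a set closed under inversion. We show that this is no obstruction.

**Lemma 3.5.** *Every map $F$ as in Theorem 2.4 is a limit of words in $C^r(B)$.*

*Proof.* Let $\mathcal S$ be the set of smooth maps $\mathbb R^{2n}\to\mathbb R^{2n}$ that can be approximated by words, on every compact set and with any finite number of derivatives. This set is closed under composition and under limits in $C^\infty_{\rm loc}$.

*Step 1: affine maps.* For $t\ge0$,
$$t_0+te\big(\log e-\log(e-\sigma)\big)\longrightarrow t_0+t\sigma\qquad\text{as }e\to\infty .$$
Taking $t=0$, we see that $\mathcal S$ contains all translations. Taking $t_0=0$, we see that it contains the forward flow of $\ell^2$ whenever $\partial\ell/\partial q_1>0$. Since $\ell^2=(-\ell)^2$, and $\mathcal S$ is closed, this holds for every $\ell$.

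By the Lie–Trotter formula, $\mathcal S$ contains the forward flow of every positive definite quadratic form. Such a linear flow is quasi-periodic, so it returns arbitrarily close to the identity at arbitrarily large times. Hence the backward flow is in $\mathcal S$ too.

Every quadratic form is a difference of positive definite ones. A second use of the Lie–Trotter formula shows that $\mathcal S$ contains all linear Hamiltonian flows. It therefore contains all affine symplectic maps.

*Step 2: a cubic shear.* For $t>0$,
$$te^2\big(\log e-\log(e-\sigma)\big)-te\,\sigma\longrightarrow\tfrac12t\sigma^2\qquad\text{as }e\to\infty .$$
With $\ell=q_1$, the first term gives an admissible shear. The second gives a linear symplectic map, which is in $\mathcal S$ by Step 1. Thus the forward flow of $q_1^3$ is in $\mathcal S$. Conjugating by $-\mathrm{Id}$ gives the backward flow.

*Step 3: polynomial shears.* Let $\mathcal P$ be the set of polynomials $f$ of one variable such that the flow of $f(q_1)$ is in $\mathcal S$ for all real times. These flows commute, so $\mathcal P$ is a vector space. It contains the polynomials of degree at most three.

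Let $f\in\mathcal P$. Conjugate the flow of $p_1^2/\kappa^2$ by the time-$\kappa$ map of $f(q_1)$. The result is the flow of
$$\big(f'(q_1)-p_1/\kappa\big)^2,$$
which therefore lies in $\mathcal S$. As $\kappa\to\infty$, it converges in $C^\infty_{\rm loc}$ to the flow of $f'(q_1)^2$. So $(f')^2\in\mathcal P$.

By polarization, $f_1'f_2'\in\mathcal P$ whenever $f_1,f_2\in\mathcal P$. Taking $f_1=\sigma^3$ and $f_2=\sigma^m$ gives $\sigma^{m+1}\in\mathcal P$. By induction, $\mathcal P$ contains all polynomials.

*Step 4: conclusion.* Conjugating by linear symplectic maps, we obtain the flow of $\ell^m$ for every linear form $\ell$ and every $m$. Any polynomial in $p$ is a linear combination of powers of linear forms in $p$, and the flows of these powers commute. So $\mathcal S$ contains all polynomial Hénon-like maps. The lemma now follows from (A3). ∎

**3.4.6. End of the proof.** We make the following choices in order, each with an error less than $\delta/4$ in $C^r(B)$.

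1. By Lemma 3.5, choose a word $\mathcal W$ close to $F$.
2. By Lemma 3.4, choose $\Theta$ and $\iota$ such that $\iota^{-1}\Theta\,\iota$ is close to $\mathcal W$.
3. With $\iota$ fixed, apply Lemma 3.1 on $\iota(B)$. This gives $\varepsilon$ and $U$ such that $(\varepsilon\iota)^{-1}\mathcal T_U\,(\varepsilon\iota)$ is close to $\iota^{-1}\Theta\,\iota$.
4. With $\varepsilon$ fixed, replace $U$ by $-2V$ for a suitable profile, as in Section 3.4.1.

Proposition 2.3 embeds the resulting level $\mathcal N$ in the Euler flow of $(M,g)$. The affine chart $z=\varepsilon\iota(\mathsf w)$ multiplies the symplectic form by a constant. Hence the return map is symplectic in this chart, and it is $\delta$-close to $F$. ∎

### 3.5. Proof of Corollary 2.5

Let $\mathcal M$ be the manifold on which $f$ acts. Embed it in $\mathbb R^n$, with $n\ge2\dim\mathcal M+3$. The embedding and its composition with $f$ are isotopic. By the isotopy extension theorem, $f$ extends to a diffeomorphism of $\mathbb R^n$ [Hir].

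Compose this extension with a diffeomorphism that fixes $\mathcal M$ pointwise and strongly contracts its normal discs. We obtain an extension $\tilde f$ for which $\mathcal K$ is a hyperbolic set in $\mathbb R^n$.

The cotangent lift
$$F(q,p)=\big(\tilde f(q),\ D\tilde f(q)^{-\mathsf T}p\big)$$
is symplectic. Along $p=0$ its derivative is $\operatorname{diag}(D\tilde f,D\tilde f^{-\mathsf T})$. So $\mathcal K\times\{0\}$ is a hyperbolic set of $F$.

Apply Theorem 2.4 with $r=1$, on a ball containing this set in its interior. For small $\delta$, (A2) gives a compact invariant set of $\mathcal T$ on which $\mathcal T$ is conjugate to $f|_{\mathcal K}$. The union of the Euler orbits through it is the required set. ∎

## Appendix A. A summary of the results quoted

**(A1) Persistence** [HPS]. A hyperbolic periodic orbit of a smooth flow continues smoothly under smooth changes of parameters. So do compact pieces of its stable and unstable manifolds. Every orbit in the stable (unstable) manifold is exponentially asymptotic in the future (past) to an orbit on the periodic one. The convergence is uniform on compact pieces and for nearby parameters, at any rate smaller than the unperturbed one.

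**(A2) Hyperbolic sets** [KH]. If a hyperbolic fixed point of a diffeomorphism has a transverse homoclinic point, then some iterate has a horseshoe. If $\mathcal K$ is a compact hyperbolic set of $F$, then every map that is sufficiently $C^1$-close to $F$ near $\mathcal K$ has a hyperbolic set on which it is topologically conjugate to $F|_{\mathcal K}$.

**(A3) Polynomial approximation** [Tur]. Let $F$ be a smooth symplectic embedding of an open ball of $\mathbb R^{2n}$ into $\mathbb R^{2n}$. On every compact subset, and for every $r$, the map $F$ is a $C^r$ limit of finite compositions of Hénon-like maps
$$(q,p)\mapsto\big(p+\eta,\ -q+\nabla f(p)\big),$$
where $\eta\in\mathbb R^n$ and $f$ is a polynomial.

## References

[AL] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).

[CF] N. Crouseilles, E. Faou, *Quasi-periodic solutions of the 2D Euler equation*, Asymptot. Anal. 81 (2013).

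[EM] D. Ebin, J. Marsden, *Groups of diffeomorphisms and the motion of an incompressible fluid*, Ann. of Math. 92 (1970).

[EPT] A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, *Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher*, J. Differential Equations 354 (2023).

[GL] M. Gidea, R. de la Llave, *Global Melnikov theory in Hamiltonian systems with general time-dependent perturbations*, arXiv:1710.01849.

[Hir] M. Hirsch, *Differential Topology*, Springer, 1976.

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[HM] P. Holmes, J. Marsden, *Horseshoes in perturbations of Hamiltonian systems with two degrees of freedom*, Comm. Math. Phys. 82 (1982).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Koz] V. Kozlov, *Symmetries, Topology and Resonances in Hamiltonian Mechanics*, Springer, 1996.

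[Ler] L. Lerman, *Hamiltonian systems with loops of a separatrix of a saddle-center*, Selecta Math. Soviet. 10 (1991).

[NS] *The Navier–Stokes equations are chaotic*, preprint, arXiv:2612.09214.

[Rag] C. Grotta Ragazzo, *Irregular dynamics and homoclinic orbits to Hamiltonian saddle centers*, Comm. Pure Appl. Math. 50 (1997).

[Tao] T. Tao, *On the universality of the incompressible Euler equation on compact manifolds*, Discrete Contin. Dyn. Syst. 38 (2018).

[TdL] F. Torres de Lizaur, *Chaos in the incompressible Euler equation on manifolds of high dimension*, Invent. Math. 228 (2022); arXiv:2104.00647.

[Tur] D. Turaev, *Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps*, Nonlinearity 16 (2003).

[Vak] S. Vakulenko, *Strange attractors for Oberbeck–Boussinesq model*, arXiv:1901.01254.

[YN] H. Yin, M. S. Nabizadeh, B. Wu, S. Wang, A. Chern, *Fluid cohomology*, ACM Trans. Graph. 42 (2023).
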